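\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Speh}{\operatorname{Speh}}
\newcommand{\diag}{\operatorname{diag}}
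\newcommand{\bs}{\backslash}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the symplectic modular symbols of $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

\begin{abstract}
The subgroup $\Sp_{2n}$ defines cycles in the locally symmetric spaces of $\GL_{2n}$ which are known to be orthogonal to all cusp forms.
We determine the Hecke module spanned by their cohomology classes, for every number field, level and algebraic coefficient system.
It is a multiplicity free sum of finite parts of Speh representations, and we give the exact list.
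In particular, over $\Q$ the symplectic modular symbol is non-zero at sufficiently deep level for every $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H\subset G$ be reductive groups over a number field $F$.
A locally symmetric space of $H$ maps properly to a locally symmetric space $Y$ of $G$, and by Poincar\'e duality it defines a class in the cohomology of $Y$.
This class is called a (generalized) modular symbol. Its pairing with a compactly supported closed form is a period integral over $H$.
The first question about it is whether it is non-zero when the level is deep enough.
A finer one is to describe the module which it generates under the Hecke operators.

Non-vanishing is classically proved by intersecting with a compact cycle of complementary dimension,
as in the work of Millson--Raghunathan \cite{MR} and, for Levi subgroups, of Ash--Borel \cite{AB}, or by pairing with a cusp form.
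Ash--Ginzburg--Rallis \cite{AGR} gave families of pairs for which the second method cannot work, since all cuspidal periods vanish.
This leaves open whether the modular symbols themselves vanish.
Speh--Venkataramana \cite{SV} obtained non-vanishing in a number of cases, including $\SL_{2n}$ over an imaginary quadratic field, by projecting to the invariant forms.

In this paper we answer both questions for the pair $(G,H)=(\GL_{2n},\Sp_{2n})$, whose cuspidal periods vanish by Jacquet--Rallis \cite{JR}.
For $F=\Q$ the cycle is a Siegel modular variety of genus $n$, sitting in codimension $n^2-1$ in a congruence quotient of $\SL_{2n}(\R)/\SO(2n)$.
Its projection to the invariant forms is zero for $n>1$.
For $n=2$ it is a special cycle for $\SO(3,3)$, but for $n\ge3$ it was, as far as we know, not known whether its class can be non-zero.
(See \cite{Sp2} for a survey of the subject.)

Fix a coefficient system $V$ with an $H$-fixed vector and let $\cM$ be the span of the symplectic modular symbols of all levels and their Hecke translates.
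Recall that the discrete spectrum of $G$ consists of the representations $\Speh(\tau,r)$, where $\tau$ is a cuspidal representation of $\GL_m(\A)$ and $mr=2n$.
We show in Theorem \ref{thm: main} that as a representation of $G(\A_f)$,
\[
\cM\simeq\bigoplus_\Pi\Pi_f^\vee,
\]
where $\Pi$ ranges over the representations $\Speh(\tau,r)$ which are cohomological with respect to $V$ and satisfy
\begin{equation} \label{eq: cond}
\text{$r$ is even, and if $F$ has a real place then $m$ is even or $r=2$.}
\end{equation}
Thus, although the cycles run into the cusps, the continuous spectrum does not contribute.
On the other hand, not every cohomological representation with a non-zero symplectic period occurs.
For $F=\Q$ and trivial coefficients, there is a summand for every non-CM newform of weight $3$ and, if $n$ is even, for every newform of weight $n+1$.
In particular, the symplectic modular symbol is non-zero for all $n$ (Corollary \ref{cor: nonzero}).

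The proof has three steps.
By an estimate of Lapid--Offen \cite{LO}, the symplectic period is continuous on the smooth vectors of the whole automorphic $L^2$-space.
Hence the modular symbol is represented by a square-integrable harmonic form,
and Offen's theorem \cite{O} reduces the computation of its components to the archimedean places.
The second step is the archimedean computation.
Local criteria for the vanishing of components of modular symbols go back to Kobayashi--Oda \cite{KO}; for the non-vanishing we use a construction of Sun \cite{Su}.
The last step is needed because a non-zero square-integrable harmonic form may well be exact.
We construct rapidly decreasing closed forms which detect the components that we have found, by truncating a residual form and correcting it with pseudo Eisenstein series.
The survival of residual classes in cohomology was studied by Franke \cite{F} for the trivial representation and by Rohlfs--Speh \cite{RS}, using pseudo Eisenstein forms, in the lowest degree.
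The components of the modular symbol are not of lowest degree when $r>2$.

We fix notation in \S\ref{sec: notation} and reduce the problem to the discrete spectrum in \S\ref{sec: reduction}.
The archimedean period is computed in \S\ref{sec: arch}.
In \S\ref{sec: constant} we analyze the constant terms of the relevant harmonic forms, and in \S\ref{sec: pseudo} we lift these forms to compactly supported classes.
The pieces are put together in \S\ref{sec: main}.

\section{Notation and preliminaries} \label{sec: notation}

\subsection{General notation}
Let $F$ be a number field with $r_\R$ real and $r_\C$ complex places, and let $\A=F_\infty\times\A_f$ be its ring of adeles.
Let $G=\GL_{2n}$ and let $H=\Sp_{2n}$ be the isometry group of
$J_{2n}=\left(\begin{smallmatrix}0&1_n\\-1_n&0\end{smallmatrix}\right)$.
We write $G_\infty=G(F_\infty)$, and similarly for other groups.
Let $A_G\subset G_\infty$ be the group of positive real scalars, and set
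\[
[G]=A_GG(F)\bs G(\A),\qquad[H]=H(F)\bs H(\A).
\]
Let $K_\infty$ be the standard maximal compact subgroup of $G_\infty$ and $K$ its identity component.
Let $\fg=\fk\oplus\fp$ be the complexified Lie algebra of $G_\infty/A_G$ with its Cartan decomposition.
For a subgroup $L$ which is stable under the Cartan involution we write $\fl=\fk_L\oplus\fp_L$ for the corresponding subalgebra of $\fg$, and $K_L=K\cap L$.
The group $K_H$ is connected. Set
\[
d=\dim\fp_H,\qquad c=\dim\fp-d=r_\R n^2+r_\C n(2n-1)-1.
\]
For a finite-dimensional vector space $W$ we denote by $\xi(W)$ a generator of its top exterior power.

Fix an irreducible algebraic representation $V$ of $\operatorname{Res}_{F/\Q}G$ over $\C$ with a non-zero $H$-fixed vector $v_H$.
We view it as a representation of $G_\infty/A_G$ by twisting with a real power of $|\det|$, and endow it with an admissible inner product.
For a $(\fg,K)$-module $W$ let
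\[
C^j(W)=\Hom_K(\ext^j\fp\otimes V,W)
\]
be the complex which computes $H^*(\fg,K;W\otimes V^*)$.
We identify $\fp$ with $\fg/\fk$, so that cochains can be evaluated on $\ext\fg\otimes V$.

\subsection{Modular symbols}
For a neat compact open subgroup $K_f$ of $G(\A_f)$ the space $Y_{K_f}=[G]/KK_f$ is an oriented manifold.
The direct limit over $K_f$ of the spaces $H^*_c(Y_{K_f};V^*)$ is the cohomology of $C^*(C_c^\infty([G]))$. We denote it by $H_c^*$.
It is an admissible representation of $G(\A_f)$, and by Poincar\'e duality the contragredient of $H^d_c$ is $\varinjlim H^c(Y_{K_f};V)$.

Let $\xi_H=\xi(\fp_H)\otimes v_H$. For a $d$-cochain $\omega$ with values in functions on $[G]$ set
\[
\cP(\omega)=\int_{[H]}\omega(\xi_H)(h)\ dh.
\]
Let $g\in G(\A_f)$. If $\omega$ is $K_f$-invariant then, up to a non-zero constant, $\cP(g\omega)$ is the integral of $\omega(\cdot\otimes v_H)$ over the cycle
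\[
[H]/K_H(H(\A_f)\cap gK_fg^{-1})\rightarrow Y_{K_f},\qquad h\mapsto hg.
\]
The classes in $H^c(Y_{K_f};V)$ of the linear forms $\omega\mapsto\cP(g\omega)$ are the \emph{symplectic modular symbols} of level $K_f$.
Let $\cM$ be their span, over all $g$ and $K_f$, in the direct limit. It is the annihilator of
\[
\cN=\{\omega\in H^d_c:\cP(g\omega)=0\text{ for all }g\in G(\A_f)\}.
\]
Thus $\cM\simeq(H^d_c/\cN)^\vee$, and $\cM^{K_f}$ is the span of the symbols of level $K_f$.

\subsection{The discrete spectrum} \label{sec: discrete}
By \cite{MW} the discrete part of $L^2([G])$ is the multiplicity free sum of the representations $\Pi=\Speh(\tau,r)$.
Here $2n=mr$, $\tau$ is a cuspidal representation of $A_{\GL_m}\bs\GL_m(\A)$, and $\Speh(\tau,r)$ is the Langlands quotient of the representation induced from
$\tau|\det|^{(r-1)/2}\otimes\dots\otimes\tau|\det|^{(1-r)/2}$.
We identify $\Pi=\Pi_\infty\otimes\Pi_f$ with its space of automorphic forms.
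The $\Pi_f$ are pairwise inequivalent \cite{JS}.
By \cite{JR, O},
\begin{equation} \label{eq: offen}
\varphi\mapsto\int_{[H]}\varphi(h)\ dh\ \text{ is non-zero on $\Speh(\tau,r)$ if and only if $r$ is even.}
\end{equation}
We say that $\Pi$ is \emph{cohomological} if $C^*(\Pi)$ has non-zero cohomology.
In this case all elements of $C^*(\Pi)$ are closed and coclosed \cite[Ch.~II]{BW}.

Let $P=MN$ be a standard parabolic subgroup of $G$. We denote the constant term along $P$ by $\varphi\mapsto\varphi_P$.
If $P$ is of type $(mr_1,\dots,mr_s)$ we call it \emph{relevant} for $\Pi$ and set
\[
\Pi_P=\delta_P^{1/2}\otimes\bigotimes_{i=1}^s\Speh(\tau,r_i)|\det|^{\nu_i},\qquad
\nu_i=\tfrac12\Big(\sum_{j<i}r_j-\sum_{j>i}r_j\Big).
\]
Let $I_P$ be the space of automorphic forms $\varphi$ on $N(\A)M(F)\bs G(\A)$ such that $\varphi(\cdot\,g)|_{M(\A)}\in\Pi_P$ for all $g\in K_\infty G(\A_f)$.
If $P$ is not relevant let $I_P=0$. Thus $I_G=\Pi$.
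It follows from the construction of the residual spectrum in \cite{MW} that the constant term maps $I_Q$ to $I_P$ whenever $P\subset Q$.

\subsection{Cohomological representations} \label{sec: VZ}
Let $x\in\sqrt{-1}\operatorname{Lie}K$.
Let $\fl$, $\fu$ and $\bar\fu$ be the sums of the eigenspaces of $x$ on $\fg$ with zero, positive and negative eigenvalues, and let $\fq=\fl\oplus\fu$, $\bar\fq=\fl\oplus\bar\fu$.
Let $L$ be the centralizer of $x$ in $G_\infty$. By the \emph{top eigenspace} of a finite-dimensional $\fk$-module we mean the eigenspace of the largest eigenvalue of $x$.

Suppose that $V^\fu$ is a line $\C y$, on which $\fl$ acts by a character $\lambda$ which is unitary up to a character of $\fg$.
Let $A_\fq(V)=A_\fq(\lambda)$ be the irreducible $(\fg,K)$-module of Vogan--Zuckerman. It has the infinitesimal character of $V$.
It contains once a $K$-type $E$ whose top eigenspace is a line $\C e\simeq\C\,\xi(\fu\cap\fp)\otimes y$, and it has no other $K$-type in common with $\ext\fp\otimes V$ \cite[\S3, \S5]{VZ}.
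We fix an invariant inner product on $E$ with $\sprod ee=1$.

The top eigenspace of $\ext\fp\otimes V$ is $(\xi(\fu\cap\fp)\wedge\ext\fp_L)\otimes y$. Therefore the relation
\begin{equation} \label{eq: VZ}
\eta\big((\xi(\fu\cap\fp)\wedge a)\otimes y\big)=\eta_L(a)e,\qquad a\in\ext\fp_L,
\end{equation}
defines an isomorphism $\eta\mapsto\eta_L$ from $C^*(A_\fq(V))$ onto $(\ext\fp_L^*)^{K_L}$.
We will use the same facts for Levi subgroups of $G$.

\section{Reduction to the discrete spectrum} \label{sec: reduction}

Fix $K_f$ and let $\mathcal{L}$ be the Fr\'echet space of smooth vectors for $G_\infty$ in $L^2([G])^{K_f}$.

\begin{lemma} \label{lem: cont}
The period $\varphi\mapsto\int_{[H]}\varphi(h)\,dh$ is a continuous linear form on $\mathcal{L}$.
\end{lemma}

\begin{proof}
By \cite[Lemma 7.4]{LO}, for every continuous compactly supported function $f$ on $G(\A)$ the integral $\int_{[H]}(f*\varphi)(h)\,dh$
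converges absolutely and is continuous in $\varphi\in L^2([G])$.
It remains to write the Dirac measure on $G_\infty$ as $f_1*X+f_2$, with $f_1,f_2\in C_c(G_\infty)$ and $X$ in the enveloping algebra \cite[\S4]{A1}.
\end{proof}

For a square-integrable form $\omega$ of degree $d$ and a cohomological $\Pi$, denote by $\omega_\Pi$ the orthogonal projection of $\omega$ to $C^d(\Pi)$.
If $\beta$ and $d\beta$ are square-integrable then $(d\beta)_\Pi=0$, since $Y_{K_f}$ is complete.
In particular, we get $G(\A_f)$-equivariant maps $H^d_c\rightarrow C^d(\Pi)$.

\begin{proposition} \label{prop: reduction}
For any $\omega\in H^d_c$ we have
\[
\cP(\omega)=\sum_\Pi\cP(\omega_\Pi),
\]
where $\Pi$ ranges over the cohomological representations in the discrete spectrum. Only finitely many $\omega_\Pi$ are non-zero.
\end{proposition}

\begin{proof}
Represent $\omega$ by a closed form in $C^d(\mathcal{L})$ for some $K_f$.
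By Kuga's lemma the Laplacian $\Delta=dd^*+d^*d$ is a constant minus the Casimir operator.
It is non-negative and essentially self-adjoint, and by Nelson's theorem the seminorms $\|\Delta^j\cdot\|$, $j\ge0$, define the topology of $C^*(\mathcal{L})$.
Hence, as $t\rightarrow\infty$, $e^{-t\Delta}\omega$ converges in $C^d(\mathcal{L})$ to the projection of $\omega$ to $\ker\Delta$.
By Borel--Garland \cite{BG}, $\ker\Delta$ is finite-dimensional and equal to $\oplus_\Pi C^d(\Pi)^{K_f}$. Thus the limit is $\sum_\Pi\omega_\Pi$.

On the other hand,
\[
\omega-e^{-t\Delta}\omega=d\beta,\qquad\beta=d^*\int_0^te^{-u\Delta}\omega\ du\in C^{d-1}(\mathcal{L}).
\]
Since the period and $v_H$ are $H_\infty$-invariant, they define a map of complexes from $C^*(\mathcal{L})$ to $C^*(\fh,K_H;\C)$.
The latter has zero differential, so that $\cP(d\beta)=0$. The proposition follows from Lemma \ref{lem: cont}.
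\end{proof}

\section{The archimedean period} \label{sec: arch}

\emph{In \S\ref{sec: arch}--\S\ref{sec: pseudo} we fix a cohomological representation $\Pi=\Speh(\tau,r)$ with $r=2k$ even.}

\subsection{The setup} \label{sec: setup}
Identify $F^{2n}$ with $F^r\otimes F^m$ in such a way that $1_r\otimes z=\diag(z,\dots,z)$.
Let $x_0\in\operatorname{Lie}K$ be the element with components $1_r\otimes z_v$, where
\[
z_v=\begin{cases}\diag(J_2,2J_2,\dots,\frac m2J_2)&v\text{ real, $m$ even,}\\
\diag(J_2,2J_2,\dots,\frac{m-1}2J_2,0)&v\text{ real, $m$ odd,}\\
\diag(\mathrm{i},2\mathrm{i},\dots,m\mathrm{i})&v\text{ complex.}\end{cases}
\]
We apply \S\ref{sec: VZ} to $x=\sqrt{-1}\,x_0\in\fg$. Thus $L=\prod_vL_v$, where
\[
L_v=\GL_r(\C)^{m/2},\qquad\GL_r(\C)^{(m-1)/2}\times\GL_r(\R),\qquad\GL_r(\C)^m
\]
in the three cases.

Since $\Pi$ is cohomological, $\tau_\infty$ is tempered with regular infinitesimal character \cite[Lemme 4.9]{C}.
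By the description of Speh representations in terms of cohomological induction (\cite{Sp1}, \cite[\S6]{VZ}),
the $(\fg,K)$-module $\Pi_\infty$ is the direct sum of the distinct modules among $A_{\kappa\fq}(V)$, $\kappa\in K_\infty$.
Here and below $\kappa$ acts on $\fg$ by the adjoint action.
If $m$ is odd then $L$ meets all components of $K_\infty$, and $\Pi_\infty=A_\fq(V)$.

Let $D=\diag(1,-1,1,\dots)\in\GL_m$. The form $J_r\otimes D$ is obtained from $J_{2n}$ by a diagonal matrix $w$ with entries $\pm1$.
The element $w_\infty\in K_\infty$ acts on all our complexes. It commutes with $G(\A_f)$ and with $\omega\mapsto\omega_\Pi$, and it intertwines the functionals $\cP$ of the two symplectic groups.
\emph{In studying $\Pi$ we may and will therefore assume that $H$ is the isometry group of $J_r\otimes D$.}

Let $\sigma$ be the involution of $\fg$ with fixed points $\fh$. It commutes with the Cartan involution.
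Since $D\,{}^tz_vD=z_v$, we have $\sigma x=-x$. Hence $\sigma\fu=\bar\fu$ and
\begin{equation} \label{eq: h}
\fh=(\fl\cap\fh)\oplus\{Y+\sigma Y:Y\in\fu\},
\end{equation}
compatibly with the Cartan decomposition.
The group $L\cap H$ is obtained from $L$ by replacing each factor $\GL_r$ with $\Sp_r$. In particular, it is connected and semisimple.

By \eqref{eq: h} we have $\fg=\fh+\fq$ and $\fk=\fk_H+\fq\cap\fk$. Therefore
\begin{equation} \label{eq: cyclic}
V=\mathcal{U}(\fh)y,\qquad E=\mathcal{U}(\fk_H)e.
\end{equation}
The first equality shows that $v_H$ is not orthogonal to $y$.
Thus, by \eqref{eq: h}, the projection of $\xi_H$ to the top eigenspace is $(\xi(\fu\cap\fp)\wedge\xi(\fp_{L\cap H}))\otimes y$, for a suitable choice of generators.
We conclude from \eqref{eq: VZ} that
\begin{equation} \label{eq: descent}
\sprod{\eta(\xi_H)}e=\eta_L(\xi(\fp_{L\cap H})),\qquad\eta\in C^d(A_\fq(V)).
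\end{equation}
Note that $\eta(\xi_H)\in E^{K_H}$.

\subsection{An invariant functional}
The next lemma is an instance of the construction of \cite{Su}; see also \cite{GSS} for Speh representations of $\GL_{2n}(\R)$.
In our situation the proof is short.

\begin{lemma} \label{lem: functional}
There is an $\fh$-invariant linear form $\ell$ on $A_\fq(V)$ such that $\ell(v)=\sprod ve$ for all $v\in E^{K_H}$.
\end{lemma}

\begin{proof}
Let $W=\mathcal{U}(\fg)\otimes_{\mathcal{U}(\bar\fq)}\C w_0$, where $\fl$ acts on $w_0$ as on $\xi(\fu)\otimes y$, and let $b=\dim\fu\cap\fk$.
Then $A_\fq(V)$ is the value on $W$ of the $b$-th derived Zuckerman functor \cite[Ch.~III, V]{KV}. Explicitly,
\[
A_\fq(V)=H^b(\fk,K_L;\C[K]\otimes W).
\]
Here we view $\C[K]\otimes W$ as a space of functions $f:K\rightarrow W$, and the cohomology is taken for the tensor product of right translation with the action on $W$.
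The group $K$ acts by left translation, and $X\in\fg$ acts by $(Xf)(\kappa)=(\Ad(\kappa^{-1})X)f(\kappa)$.

By \eqref{eq: h} and the Poincar\'e--Birkhoff--Witt theorem, $W\simeq\mathcal{U}(\fh)\otimes_{\mathcal{U}(\fl\cap\fh)}\C w_0$ as an $\fh$-module.
The semisimple algebra $\fl\cap\fh$ annihilates $w_0$. Hence there is an $\fh$-invariant form $\ell_0$ on $W$ with $\ell_0(w_0)=1$.
The form
\[
\ell_1(f)=\int_{K_H}\ell_0(f(\kappa))\ d\kappa\qquad(\operatorname{vol}K_H=1)
\]
is invariant under the tensor product action of $\fk_H$, and it vanishes on $Xf$ for $X\in\fh$.
The homogeneous space $K_H/K_{L\cap H}$ is compact, connected and oriented, of dimension $b$.
Restriction to $\fk_H$ followed by $\ell_1$ therefore gives an $\fh$-invariant map
\[
\ell:A_\fq(V)\rightarrow H^b(\fk_H,K_{L\cap H};\C)=\C.
\]

The $E$-isotypic part of $A_\fq(V)$ is computed by the complex $\Hom_{K_L}(\ext(\fk/\fk_L),E^*\otimes W)$.
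The smallest eigenvalue of $x$ on $E^*\otimes W$ equals its largest eigenvalue on $\ext(\fk/\fk_L)$, and the two eigenspaces are the isomorphic lines spanned by
$\sprod\cdot e\otimes w_0$ and $\xi(\fu\cap\fk)$. So this complex is one-dimensional.
Consequently, with a suitable normalization, $v\in E$ is represented by the cocycle which takes $\xi(\fu\cap\fk)$ to the function
$\kappa\mapsto\sprod{\kappa^{-1}v}ew_0$ and vanishes on the other eigenspaces of $x$.
By \eqref{eq: h} we can choose $\xi(\fk_H/\fk_{L\cap H})$ with top component $\xi(\fu\cap\fk)$. Then
$\ell(v)=\int_{K_H}\sprod{\kappa^{-1}v}e\,d\kappa$, as required.
\end{proof}

\subsection{Invariant forms}
If $P=MN$ is relevant of type $(mr_1,\dots,mr_s)$ then $x\in\fm$, and $L\cap M$ is obtained from $L$ by replacing each factor $\GL_r$ with $\GL_{r_1}\times\dots\times\GL_{r_s}$.

\begin{lemma} \label{lem: forms}
\begin{enumerate}
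\item If \eqref{eq: cond} fails then every element of $(\ext\fp_L^*)^{K_L}$ vanishes on $\xi(\fp_{L\cap H})$.
\item If \eqref{eq: cond} holds then there is $\eta^0_L\in(\ext\fp_L^*)^{K_L}$ of degree $\dim\fp_{L\cap H}$ which is non-zero on $\xi(\fp_{L\cap H})$,
and whose restriction to $\fp_{L\cap M}$ is zero for every relevant $P\ne G$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat the factors of $L$ separately.
(The forms which we construct vanish in the central directions, so that they descend modulo $A_G$.)

For a factor $\GL_r(\C)$ the invariant forms make up the cohomology of $\mathrm{U}(r)$.
This is the exterior algebra on the forms $\alpha_{2j-1}=\operatorname{tr}X^{2j-1}$, $j=1,\dots,r$, where $X$ is the tautological matrix-valued $1$-form.
The restrictions of $\alpha_3,\alpha_7,\dots,\alpha_{2r-1}$ to the compact symplectic group of rank $k$ freely generate its cohomology.
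Hence $\alpha_3\wedge\alpha_7\wedge\dots\wedge\alpha_{2r-1}$ restricts to a volume form.
It restricts to zero on proper Levi subgroups, because $\operatorname{tr}X^{2r-1}$ vanishes on matrices of size less than $r$.

For a factor $\GL_r(\R)$ the invariant forms make up the cohomology of $\mathrm{U}(r)/\SO(r)$.
It is generated by classes of odd degree and the Euler class, which has degree $2k$ and square zero.
The symmetric space of $\Sp_r(\R)$ has dimension $k(k+1)$ and carries no invariant forms of odd degree.
If $k>1$ then $k(k+1)>2k$, and no invariant form restricts to its volume form.
If $k=1$ then the Euler class is the area form of the upper half-plane, and it vanishes on the diagonal matrices.

Finally, \eqref{eq: cond} fails precisely when $k>1$ and $L$ has a factor $\GL_r(\R)$.
\end{proof}

When \eqref{eq: cond} holds, let $\eta^0\in C^d(A_\fq(V))\subset C^d(\Pi_\infty)$ be the cochain which corresponds to $\eta^0_L$.

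\begin{proposition} \label{prop: local}
If \eqref{eq: cond} fails then $\cP$ vanishes on $C^d(\Pi)$.
If \eqref{eq: cond} holds then there are non-zero linear forms $\cP_\infty$ on $C^d(\Pi_\infty)$ and $\cP_f$ on $\Pi_f$ such that
$\cP=\cP_\infty\otimes\cP_f$ on $C^d(\Pi)$ and $\cP_\infty(\eta^0)\ne0$.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq: cond} fails. Then $m$ is odd and $\Pi_\infty=A_\fq(V)$.
For any $\eta\in C^d(\Pi_\infty)$ the $K_H$-fixed vector $\eta(\xi_H)$ is orthogonal to $e$, by \eqref{eq: descent} and Lemma \ref{lem: forms}.
By \eqref{eq: cyclic} it is zero.

Suppose that \eqref{eq: cond} holds. Extend the form $\ell$ of Lemma \ref{lem: functional} to $\Pi_\infty$ by zero on the other summands.
By \eqref{eq: descent} we have $\ell(\eta^0(\xi_H))\ne0$.
The space of $\fh$-invariant forms on $\Pi_\infty$ is at most one-dimensional.
Indeed, at each archimedean place such forms are automatically continuous \cite{BD}, and $(\GL_{2n},\Sp_{2n})$ is a Gelfand pair over $\R$ and $\C$ \cite{AS, Sa}.
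Hence the period on $\Pi$ is $\ell\otimes\cP_f$ for some $\cP_f$, which is non-zero by \eqref{eq: offen}.
Take $\cP_\infty(\eta)=\ell(\eta(\xi_H))$.
\end{proof}

\section{Constant terms} \label{sec: constant}

We would like to show that the constant terms of $\eta^0$ are exact, with primitives which are compatible as the parabolic subgroup varies.
To that end we define a system of acyclic subcomplexes of the complexes $C^*(I_P)$.

Let $P=MN$ be relevant. Since $\fq\cap\fm$ normalizes $\fu\cap\fn$, it stabilizes the line through
\[
y_P=\xi(\fu\cap\fn)\otimes y\in\ext\fn\otimes V.
\]
Thus $y_P$ generates an irreducible $\fm$-module $U_P$, and $U_P^{\fu\cap\fm}=\C y_P$. The space $U_P$ is stable under $M_\infty$.

\begin{lemma} \label{lem: kostant}
The module $U_P$ has the same infinitesimal character as $\Pi_{P,\infty}$.
It is the entire summand of $\ext\fn\otimes V$ with this infinitesimal character.
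\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\fl\cap\fm$ and a positive system in $\fl\cap\fm$, with half sum $\rho_{L\cap M}$.
Write $\rho(\cdot)$ for the half sum of the roots in a subspace. The infinitesimal character of $U_P$ is represented by
$\lambda+2\rho(\fu\cap\fn)+\rho(\fu\cap\fm)+\rho_{L\cap M}$.
We have
\[
\rho(\fn)=\rho(\fu\cap\fn)+\rho(\fl\cap\fn)-\rho(\fu\cap\fn^-),
\]
where $\fn^-$ is opposite to $\fn$. Hence this representative equals $\rho(\fn)$ plus
\begin{equation} \label{eq: infchar}
(\lambda+\rho(\fu))+\rho_{L\cap M}-\rho(\fl\cap\fn).
\end{equation}
Fix an embedding of $F$ in $\C$. In the corresponding copy of $\mathfrak{gl}_{2n}$ the algebra $\fl$ is $\mathfrak{gl}_r^m$.
The character $\lambda+\rho(\fu)$ is constant on each of the $m$ factors.
Since $\Pi_\infty$ has the infinitesimal character of $V$, these $m$ constants form the infinitesimal character of $\tau$.
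On the $i$-th block of any factor, $-\rho(\fl\cap\fn)$ is the constant $\nu_i$, and $\rho_{L\cap M}$ is $(\frac{r_i-1}2,\dots,\frac{1-r_i}2)$.
Thus \eqref{eq: infchar} is the infinitesimal character of $\otimes_i\Speh(\tau,r_i)|\det|^{\nu_i}$. This gives the first part.

Moreover, \eqref{eq: infchar} is conjugate under the Weyl group of $\fg$ to the infinitesimal character of $V$.
By Kostant \cite[Lemma 5.12 and Theorem 5.14]{K}, an irreducible $\fm$-module with this property occurs exactly once in $\ext\fn\otimes V$.
\end{proof}

\begin{definition}
Let $Z_P$ be the space of $\beta\in C^*(I_P)$ such that the function $\beta(a\wedge u)$ vanishes on $P_\infty G(\A_f)$ for all $a\in\ext\fm$ and $u\in U_P$.
If $P$ is not relevant let $Z_P=0$.
\end{definition}

\begin{lemma} \label{lem: acyclic}
The space $Z_P$ is an acyclic subcomplex of $C^*(I_P)$. If $P\subset Q$ then the constant term maps $Z_Q$ to $Z_P$.
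\end{lemma}

\begin{proof}
We may assume that $P$ is relevant. Let $W$ be the space of restrictions of elements of $I_P$ to $P_\infty G(\A_f)$.
It is a multiple of $\Pi_{P,\infty}$ with trivial action of $\fn$.
Since $G_\infty=P_\infty K$, restriction identifies $C^*(I_P)$ with $C^*(\fm\oplus\fn,K_M;W\otimes V^*)$ (cf.~\cite[Ch.~III]{BW}).
This is the total complex of
\[
C^*\big(\fm,K_M;\Hom(\ext\fn\otimes V,W)\big),
\]
where $\ext\fn\otimes V$ carries the differential of Lie algebra homology.
Write $\ext\fn\otimes V=U_P\oplus U_P'$ according to infinitesimal characters, as in Lemma \ref{lem: kostant}.
The differential commutes with $\fm$, so this is a decomposition of complexes. The summand of $C^*(I_P)$ which corresponds to $U_P'$ is $Z_P$.
By Wigner's lemma $H^*(\fm,K_M;\Hom(U,W))=0$ for every constituent $U$ of $U_P'$. Hence $Z_P$ is acyclic.

Let $Q=M'N'\supset P$. Up to a scalar, $y_P=\xi(\fu\cap\fn\cap\fm')\wedge y_Q$. Therefore $U_P\subset\ext\fm'\wedge U_Q$.
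If $\beta\in Z_Q$, $a\in\ext\fm$ and $u\in U_P$, it follows that $\beta(a\wedge u)$ vanishes on $Q_\infty G(\A_f)$.
This set contains $N(\A)P_\infty G(\A_f)$, so that $\beta_P\in Z_P$.
\end{proof}

\begin{proposition} \label{prop: constant}
Assume \eqref{eq: cond} and let $\eta=\eta^0\otimes\phi$ with $\phi\in\Pi_f$. Then $\eta_P\in Z_P$ for all $P\ne G$.
\end{proposition}

\begin{proof}
Again we may assume that $P$ is relevant. Let
\[
B=(\xi(\fu\cap\fp)\wedge\ext\fp_{L\cap M})\otimes y.
\]
We claim that $\eta^0$ vanishes on $\kappa B$ for all $\kappa\in K_\infty$.
For $\kappa=1$ this is Lemma \ref{lem: forms}. The claim follows for $\kappa\in K\cdot(K_\infty\cap L\cap M)$, and this is all of $K_\infty$ if $m$ is odd.
Suppose that $m$ is even and $\kappa\notin K$. Then $\det\kappa_v=-1$ at some real place $v$.
In suitable standard coordinates for $\SO(2n)$, both $x_v$ and the highest weight of $E$ at $v$ are decreasing sequences of positive numbers.
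(For the latter, note that $\lambda$ has non-negative coordinates and that the weights $2e_i$ occur in $\fu\cap\fp$.)
The Weyl orbit attached to $\kappa_vx_v$ is obtained from $x_v$ by permutations and an odd number of sign changes.
Hence the largest eigenvalue of $\kappa x$ on $E$ is strictly smaller than that of $x$.
The latter is the eigenvalue of $\kappa x$ on $\kappa B$. Since $\eta^0$ takes values in $E$, the claim follows.

Now fix $g\in G(\A_f)$ and consider the $K_M$-equivariant map
\[
\Phi:\ext\fp_M\otimes U_P\rightarrow\Pi_P,\qquad\Phi(a\otimes u)=\eta_P(a\wedge u)(\cdot\,g)|_{M(\A)}.
\]
We need to show that $\Phi=0$.
Apply the description of \S\ref{sec: setup} to each $\Speh(\tau,r_i)$.
In view of Lemma \ref{lem: kostant}, the $(\fm,K_M^\circ)$-module $\Pi_P$ is a direct sum of modules $A_{\kappa\fq\cap\fm}(U_P)$ with $\kappa\in K_\infty\cap M$.
By \eqref{eq: VZ} for $M$, it suffices to check that $\Phi$ vanishes on the translates by these $\kappa$ of
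\[
(\xi(\fu\cap\fp_M)\wedge\ext\fp_{L\cap M})\otimes y_P.
\]
The isomorphism $\fp_M\oplus\fn\simeq\fg/\fk=\fp$ commutes with $x$. So it carries $(\fu\cap\fp_M)\oplus(\fu\cap\fn)$ to $\fu\cap\fp$, and the displayed space to $B$.
It also commutes with $K_\infty\cap M$. The proposition follows from the claim.
\end{proof}

\section{Pseudo Eisenstein forms} \label{sec: pseudo}

We use the standard notation $H_0:G(\A)\rightarrow\fa_0$ for the Iwasawa projection, and $\varpi_1,\dots,\varpi_{2n-1}$ for the fundamental weights.
For $S\subset\{1,\dots,2n-1\}$ let $P_S$ be the standard parabolic subgroup whose set of fundamental weights is $\{\varpi_i:i\in S\}$. Thus $P_\emptyset=G$.

Let $\Lambda^{T,Q}$ be Arthur's truncation operator relative to a parabolic subgroup $Q=MN$, and $\Lambda^T=\Lambda^{T,G}$.
Recall from \cite[\S1]{A2} that for sufficiently regular $T$ it acts as an orthogonal projection on $L^2(M(F)\bs M(\A)^1)$,
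and that it takes automorphic forms to functions which are rapidly decreasing on Siegel sets of $M(\A)^1$, locally uniformly in $T$.
It fixes any given continuous compactly supported function once $T$ is large. Hence it tends strongly to the identity.

\begin{proposition} \label{prop: lift}
Let $\eta\in C^d(\Pi)$ be such that $\eta_P\in Z_P$ for all $P\ne G$. Then $\eta=\omega_\Pi$ for some $\omega\in H^d_c$.
\end{proposition}

\begin{proof}
Choose a neat open subgroup $K_f$ of the standard maximal compact subgroup of $G(\A_f)$ which fixes $\eta$. All forms below are $K_f$-invariant.
For $i\in S$ let $\epsilon(i,S)=(-1)^{\#\{j\in S:j<i\}}$.
Set $\beta_\emptyset=\eta$. By induction on $|S|$ we choose $\beta_S\in Z_{P_S}$ of degree $d-|S|$, for $S\ne\emptyset$, such that
\begin{equation} \label{eq: cech}
(-1)^{|S|}d\beta_S+\sum_{i\in S}\epsilon(i,S)(\beta_{S\setminus\{i\}})_{P_S}=0.
\end{equation}
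This is possible by Lemma \ref{lem: acyclic}. Indeed, the sum belongs to $Z_{P_S}$.
It is closed, because $d\eta=0$ and because, for $|S|>1$, each $\beta_{S\setminus\{i,j\}}$ appears in its differential twice with opposite signs.

Fix $T_0$ in the open positive chamber, and a smooth non-decreasing function $f$ on $\R$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.
For $t\gg1$ let $f_i(g)=f(\sprod{\varpi_i}{H_0(g)-tT_0})$.
Write $f_S=\prod_{i\in S}f_i$, and let $\theta_S$ be the wedge product of the $df_i$, $i\in S$, in increasing order. Define
\[
\psi_{S'}=\sum_{S\subset S'}f_{S'\setminus S}\,\theta_S\wedge(\beta_S)_{P_{S'}}.
\]
This is a $d$-form which is left invariant under $P_{S'}(F)$.
Its differential is the sum over $S\subset S'$ of the wedge product of $f_{S'\setminus S}\,\theta_S$ with the constant term of the left-hand side of \eqref{eq: cech}.
Hence it is closed. Consider the sum of pseudo Eisenstein series
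\[
\omega^t(g)=\sum_{S'}(-1)^{|S'|}\sum_{\gamma\in P_{S'}(F)\bs G(F)}\psi_{S'}(\gamma g).
\]
The sum is locally finite by \cite[Lemma 5.1]{A1}. Thus $\omega^t$ is a smooth closed form.

We collect the terms with a given $S$. Writing $Q=P_S$, we get
\[
\omega^t=\sum_S(-1)^{|S|}\omega^t_S,\qquad\omega^t_S(g)=\sum_{\gamma\in Q(F)\bs G(F)}(\theta_S\wedge\beta_S^t)(\gamma g),
\]
where
\[
\beta_S^t(g)=\sum_{S'\supset S}(-1)^{|S'\setminus S|}\sum_{\delta\in P_{S'}(F)\bs Q(F)}f_{S'\setminus S}(\delta g)(\beta_S)_{P_{S'}}(\delta g).
\]
Since $f(u)=\int_0^1\mathbf{1}_{u>s}f'(s)\,ds$, we have
\begin{equation} \label{eq: average}
\beta_S^t(g)=\int\Lambda^{T,Q}\beta_S(g)\prod_{i\notin S}f'(s_i)\,ds_i,
\end{equation}
where $T\in\fa_0^G$ is determined by $\sprod{\varpi_i}{T-tT_0}=s_i$ for $i\notin S$ and $\sprod{\varpi_i}{T-H_0(g)}=0$ for $i\in S$.
On the support of $\theta_S$, both $T-tT_0$ and the projection of $H_0(g)-tT_0$ to $\fa_Q^G$ are bounded independently of $t$. So are the coefficients of $\theta_S$.
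In particular, $\theta_S\wedge\beta^t_S$ is compactly supported along $\fa_Q^G$ and rapidly decreasing along the Levi subgroup.
Therefore $\omega_S^t$ is rapidly decreasing (see for instance \cite[Lemma 2.3]{LO}).

By Borel \cite[Theorem 5.2]{B}, a closed rapidly decreasing form differs from a closed compactly supported one by the differential of a rapidly decreasing form.
Hence $\omega^t_\Pi$ lies in the image of $(H^d_c)^{K_f}$ in the finite-dimensional space $C^d(\Pi)^{K_f}$.
It remains to show that $\omega^t_\Pi\rightarrow\eta$ as $t\rightarrow\infty$.

Let $\alpha\in C^d(\Pi)^{K_f}$. By \eqref{eq: average}, $\omega^t_\emptyset$ is an average of the forms $\Lambda^T\eta$ with $T-tT_0$ bounded.
So $(\omega^t_\emptyset,\alpha)\rightarrow(\eta,\alpha)$. For $S\ne\emptyset$ and $Q=P_S=MN$ relevant, unfolding gives
\[
(\omega^t_S,\alpha)=\int_{A_GN(\A)M(F)\bs G(\A)}\sprod{(\theta_S\wedge\beta_S^t)(g)}{\alpha_Q(g)}\ dg.
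\]
The coefficients of $\beta_S$ and $\alpha_Q$ belong to $I_Q$. Thus they are square-integrable over $M(F)\bs M(\A)^1$,
and they transform under the positive real points of the center of $M$ by $\delta_Q^{1/2}e^{\sprod\nu{H_0(\cdot)}}$, where $\nu=(\nu_1,\dots,\nu_s)$ is as in \S\ref{sec: discrete}.
Using the Iwasawa decomposition, \eqref{eq: average} and the Cauchy--Schwarz inequality we obtain
\[
(\omega^t_S,\alpha)=O(e^{2t\sprod\nu{T_0}}).
\]
Since $\nu_1<\dots<\nu_s$ and $\sum r_i\nu_i=0$, we have $\sprod\nu{T_0}<0$. If $Q$ is not relevant then $\omega^t_S=0$. The proposition follows.
\end{proof}

\section{The main result} \label{sec: main}

Let $\cE(V)$ be the set of representations $\Pi=\Speh(\tau,2k)$ in the discrete spectrum of $L^2([G])$, with $\tau$ cuspidal on $\GL_m(\A)$ and $n=mk$, such that
\begin{itemize}
\item $H^*(\fg,K;\Pi_\infty\otimes V^*)\ne0$, and
\item $F$ is totally imaginary, or $m$ is even, or $k=1$.
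\end{itemize}

\begin{theorem} \label{thm: main}
The span $\cM$ of the symplectic modular symbols in $\varinjlim H^c(Y_{K_f};V)$ satisfies
\[
\cM\simeq\bigoplus_{\Pi\in\cE(V)}\Pi_f^\vee
\]
as a representation of $G(\A_f)$.
In particular, the symbols of level $K_f$ span a space of dimension $\sum_{\Pi\in\cE(V)}\dim\Pi_f^{K_f}$.
\end{theorem}

\begin{proof}
For $\Pi\in\cE(V)$ write $\cP=\cP_{\Pi,\infty}\otimes\cP_{\Pi,f}$ on $C^d(\Pi)$ as in Proposition \ref{prop: local}.
Consider the equivariant map
\[
\Theta=(\Theta_\Pi):H^d_c\rightarrow\bigoplus_{\Pi\in\cE(V)}\Pi_f,\qquad\Theta_\Pi(\omega)=(\cP_{\Pi,\infty}\otimes1)(\omega_\Pi).
\]
If $\Pi$ is cohomological but not in $\cE(V)$ then $\cP$ vanishes on $C^d(\Pi)$, by \eqref{eq: offen} and Proposition \ref{prop: local}.
Thus, Proposition \ref{prop: reduction} gives
\[
\cP(g\omega)=\sum_{\Pi\in\cE(V)}\cP_{\Pi,f}(g\,\Theta_\Pi(\omega)),\qquad g\in G(\A_f).
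\]
The $\Pi_f$ are irreducible and pairwise inequivalent, so every subrepresentation of their sum is a sum of some of them.
Since each $\cP_{\Pi,f}$ is non-zero, we infer that $\cN=\ker\Theta$.

Let $\Pi\in\cE(V)$ and $\phi\in\Pi_f$. By Propositions \ref{prop: constant} and \ref{prop: lift} there is $\omega\in H^d_c$ with $\omega_\Pi=\eta^0\otimes\phi$.
As $\cP_{\Pi,\infty}(\eta^0)\ne0$, it follows that $\Theta_\Pi\ne0$.
(By \S\ref{sec: setup}, this conclusion does not depend on the conjugate of $H$ used for $\Pi$.)
Hence $\Theta$ is onto, and $H^d_c/\cN\simeq\oplus_{\Pi\in\cE(V)}\Pi_f$. The theorem follows by passing to contragredients.
\end{proof}

For $V=\C$ the representation $\Speh(\tau,2k)$ is cohomological if and only if $\tau$ has infinitesimal character
\begin{equation} \label{eq: weight}
k(m-1,m-3,\dots,1-m)
\end{equation}
at every embedding of $F$ in $\C$.

\begin{corollary} \label{cor: nonzero}
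Let $V=\C$. If $F$ is totally real or totally imaginary, or if $n$ is even, then $\cM\ne0$.
In particular, for every $n\ge2$ there is $N_0\ge3$ such that for all multiples $N$ of $N_0$, the Siegel modular variety
$(\Gamma(N)\cap\Sp_{2n}(\Z))\bs\Sp_{2n}(\R)/\mathrm{U}(n)$ has a non-zero class in $H^{n^2-1}(\Gamma(N);\Q)$,
where $\Gamma(N)$ is the principal congruence subgroup of $\SL_{2n}(\Z)$.
\end{corollary}

\begin{proof}
We exhibit an element of $\cE(\C)$.
If $F$ is totally imaginary, or if $n=1$, take the trivial representation.
If $n$ is even take $m=2$ and $k=n/2$. Let $F'$ be an imaginary quadratic field not contained in $F$, and let $\chi$ be a Hecke character of $F'$ of infinity type $(z/|z|)^n$.
The automorphic induction to $\GL_2(\A)$ of $\chi\circ N_{FF'/F'}$ is cuspidal and satisfies \eqref{eq: weight}.
(For $F=\Q$ any newform of weight $n+1$ will do.)
If $F$ is totally real take $m=n$ and $k=1$, and let $\tau$ be the $(n-1)$-st symmetric power of a non-CM Hilbert newform of parallel weight $3$.
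It exists and is cuspidal by Newton--Thorne \cite{NT1, NT2}, and it satisfies \eqref{eq: weight}.

For the last statement let $F=\Q$ and choose $\omega\in H^d_c$ with $\cP(\omega)\ne0$.
It is fixed by the principal congruence subgroup of $G(\A_f)$ of some level $N_0\ge3$.
By strong approximation for $H$, for any multiple $N$ of $N_0$ the number $\cP(\omega)$ is a multiple of the integral of $\omega$ over the cycle in the statement.
\end{proof}

\begin{remark}
The corollary leaves out the case where $n>1$ is odd and $F$ has both real and complex places.
There, Theorem \ref{thm: main} says that $\cM\ne0$ for $V=\C$ if and only if $\GL_n(\A)$ has a cuspidal representation with infinitesimal character $(n-1,n-3,\dots,1-n)$
at every embedding. We do not address this existence question.
\end{remark}

\end{document}
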